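\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\newcommand{\Curr}{\mathrm{Curr}}
\newcommand{\PC}{\mathbb{P}\mathrm{Curr}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hG}{\widehat G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}

\title[North-south dynamics for hyperbolic groups]{Generalized north-south dynamics on the geodesic currents of a hyperbolic group}
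\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every outer automorphism of every non-elementary word-hyperbolic group $G$ acts on $\PC(G)$ with uniform generalized north-south dynamics: compact sets that avoid the currents with bounded forward orbit are attracted to a finite-dimensional simplex. After passing to a power every orbit converges, and every current has exact polynomial-exponential asymptotics. The automorphism may be reducible, toroidal or polynomially growing, and the group may have torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston \cite{Th} showed that a pseudo-Anosov mapping class acts on projective measured laminations with north-south dynamics, and Ivanov \cite{Iva} showed that the convergence is uniform on compact sets. Measured laminations are examples of geodesic currents. Bonahon \cite{Bo} defined currents for an arbitrary hyperbolic group $G$, and $\Out(G)$ acts on the compact space $\PC(G)$ of their projective classes. One can therefore ask how much of Thurston's picture holds for an arbitrary automorphism of an arbitrary hyperbolic group.

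Martin \cite{Martin} proved north-south dynamics for atoroidal fully irreducible automorphisms of a free group $F_N$. Uyanik \cite[Theorem A]{U1} treated a pseudo-Anosov map $f$ of a surface with boundary, where an exceptional set appears. It is the convex hull $H_0(f)$ of the unstable lamination and the boundary curves, and compact sets disjoint from it converge uniformly to the stable lamination. For closed surfaces see \cite{EU}. Lustig and Uyanik \cite{LU,U2} showed that atoroidal elements of $\Out(F_N)$ have north-south dynamics between two simplices, and \cite{LU} also proves convergence of the orbits of rational currents under a train track hypothesis. Clay and Uyanik \cite{CU} allowed automorphisms that are atoroidal on an invariant free factor of corank one. Gupta \cite{Gup} and Guerch \cite{Gue} work with relative currents. Guerch's theorem applies to every exponentially growing element of $\Out(F_N)$, on a space from which the polynomially growing part has been removed.

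Beyond free and surface groups, the closest results we know concern lengths. For torsion-free hyperbolic groups, Dahmani and Krishna \cite{DK} proved that a conjugacy class grows at most polynomially or at least exponentially. Coulon, Hilion, Horbez and Levitt \cite{CHHL} proved that its length is comparable to $n^s\lambda^n$.

We remove all hypotheses on the automorphism and on the group. Let $G$ be a non-elementary hyperbolic group and $\varphi\in\Out(G)$. Write $|\mu|$ for the length of a current with respect to a word metric, and put
\[
H_0(\varphi):=\{[\mu]\in\PC(G)\mid \sup_{n\ge0}|\varphi^n\mu|<\infty\},\qquad H_1(\varphi):=H_0(\varphi^{-1}),
\]
\[
W_\pm:=\{\mu\in\Curr(G)\mid \varphi^{\mp n}\mu\to0\text{ as }n\to\infty\}.
\]
A \emph{simplex} in $\PC(G)$ is the convex hull of a finite, possibly empty, set of ergodic currents.

\begin{theor}\label{A}
The set $H_0(\varphi)$ is compact, and there is a $\varphi$-invariant simplex $\Delta_+$ with the following property. For every compact set $K\subset\PC(G)\setminus H_0(\varphi)$ and every neighborhood $U$ of $\Delta_+$, we have $\varphi^n(K)\subset U$ for all large $n$. Moreover, for some $p\ge1$:
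\begin{enumerate}
\item $W_+$ is spanned by finitely many ergodic currents, each multiplied by $\varphi^p$ by a number greater than $1$. The vertices of $\Delta_+$ are these currents and finitely many rational currents fixed by $\varphi^p$. Rational vertices occur only if some current has unbounded polynomial growth.
\item $H_0(\varphi)=\{[\nu+\rho]\mid \nu\in W_-,\ \rho\in\Curr(G),\ \varphi^p\rho=\rho,\ \nu+\rho\neq0\}$.
\end{enumerate}
The same holds for $\varphi^{-1}$, with $H_1(\varphi)$ and a simplex $\Delta_-$, and with $W_+$ and $W_-$ exchanged.
\end{theor}

For a pseudo-Anosov map $f$ of a surface with boundary, $H_0(\varphi)$ is the set $H_0(f)$ above and $\Delta_+$ is the stable lamination, by \cite[Theorem 3.4]{U1}. So in that case Theorem \ref{A} is the main theorem of \cite{U1}. Our second result describes every individual orbit.

\begin{theor}\label{B}
There are $p\ge1$ and a finite set of pairs $(s,\lambda)$, with $s\ge0$ an integer and $\lambda>0$, such that for every nonzero $\mu\in\Curr(G)$ and one of these pairs the limit
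\[
\mu_\infty=\lim_{n\to\infty}\frac{\varphi^{pn}\mu}{n^s\lambda^n}
\]
exists and is nonzero. It satisfies $\varphi^p\mu_\infty=\lambda\mu_\infty$. If $[\mu]\notin H_0(\varphi)$, then $[\mu_\infty]\in\Delta_+$.
\end{theor}

In particular, for hyperbolic groups the two-sided length estimates of \cite{CHHL} become limits once stable lengths are used. Call $\varphi$ \emph{atoroidal} if no conjugacy class of infinite order is $\varphi$-periodic.

\begin{corol}\label{C}
The sets $H_0(\varphi)$ and $H_1(\varphi)$ are disjoint if and only if $\varphi$ is atoroidal. In that case they equal $\Delta_-$ and $\Delta_+$, so $\varphi$ has uniform north-south dynamics between two disjoint simplices.
\end{corol}

The proof has two parts. In Section \ref{spec} we show that $\varphi$ acts on a Banach space containing the currents with essential spectrum in the unit circle. This turns exponential growth into finite-dimensional linear algebra. In Sections \ref{torus} and \ref{tt} we construct a cone of polynomially growing currents with explicit expansions, and we bound the distance from an arbitrary current to this cone. Section \ref{final} combines the two parts.

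Several ingredients come from earlier work. Our potentials are a symmetric form of the hyperbolic metric potentials of Cantrell, Reyes and Sert (see \cite{CMR}). For word metrics, the extension of length to currents is in \cite{EPS}. The spectral argument is of Lasota--Yorke type, as in \cite{Hen}. Our pairs of strands are the palangres of \cite{CHHL}, and the induction over splittings follows the scheme of \cite{DK,CHHL}. The train track lemmas adapt arguments of \cite{BH,BFH,Br1}. For conjugacy classes in free groups, inequality \eqref{convex} is due to Brinkmann \cite{Br2}.

\section{Preliminaries}

In Sections 2--5 the hyperbolic group $G$ may be elementary. We fix $\Phi\in\Aut(G)$ representing $\varphi$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $G$, $\Phi$ and the finite data fixed at that point of the argument.

\subsection{Geodesic Currents and Potentials}

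Fix a word metric $d$, and write $|g|=d(1,g)$ and $(x|z)_y$ for the Gromov product. Choose $\delta$ so that any three points of $G$ have a \emph{center}, a point at which the three Gromov products are at most $\delta$.

A \emph{geodesic current} is a locally finite Borel measure on the space $\partial^2G$ of pairs of distinct boundary points, invariant under $G$ and under the flip. The cone $\Curr(G)$ has the weak* topology. For $g$ of infinite order, $\eta_g$ is the sum over $h\in G/\langle g\rangle$ of the Dirac masses at $(hg^-,hg^+)$ and $(hg^+,hg^-)$. For $g$ of finite order, $\eta_g=0$. Multiples of the $\eta_g$ are called \emph{rational}, and they are dense \cite{Bo}. A nonzero current is \emph{ergodic} if it is not a sum of two nonzero mutually singular currents.

A \emph{potential} is a symmetric $G$-invariant function $q\colon G\times G\to\mathbb R$ for which
\[
\|q\|:=\max\Big\{\sup_{d(x,y)\le1}|q(x,y)|,\ \sup_{(x|z)_y\le\delta}|q(x,z)-q(x,y)-q(y,z)|\Big\}
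\]
is finite. Potentials form a Banach space $E$ containing $d$. Let $[x,y]\in E^*$ be evaluation at $(x,y)$, and put $|\xi|:=\xi(d)$ for $\xi\in E^*$. Then $\|[x,y]\|\lesssim1+d(x,y)$. If $c$ is a center of $x,y,z$, cutting the three sides at $c$ gives
\begin{equation}\label{tripod}
\big\|[x,z]-[x,y]-[y,z]+2[y,c]\big\|\le3 .
\end{equation}
Hence $[x,z]=[x,y]+[y,z]+O(1+(x|z)_y)$, and moving an endpoint by a bounded amount changes $[x,y]$ by $O(1)$. Automorphisms are quasi-isometries, so they act on $E$ and $E^*$ by bounded operators, with $\Phi[x,y]=[\Phi x,\Phi y]$.

\begin{lem}\label{embed}
Signed currents embed linearly and equivariantly in $E^*$. On $\Curr(G)$ the embedding is weak* continuous, and $\eta_g=\lim_k[1,g^k]/k$. For $\mu\in\Curr(G)$ we have $\|\mu\|\asymp|\mu|$, and the set $\{|\mu|\le1\}$ is compact.
\end{lem}

\begin{proof}
Let $\Gamma$ be the compact space of geodesics $\gamma\colon\Z\to G$ with $\gamma(0)=1$, with its shift map. A finite shift-invariant measure $m$ on $\Gamma$ defines a $G$-invariant measure on unparametrized geodesics. Passing to endpoints and symmetrizing gives a current $\mu_m$. The map $m\mapsto\mu_m$ is linear, continuous and proper. Its image contains the rational currents, so it is onto. For $q\in E$ put
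\[
m(q)=\lim_{n\to\infty}\frac1n\int q(1,\gamma(n))\,dm .
\]
The $n$-th term is within $\|q\|m(\Gamma)/n$ of the limit. So $m(q)$ is continuous in $m$, $|m(q)|\lesssim\|q\|m(\Gamma)$, and $m(d)=m(\Gamma)$.

Let $N_n(\gamma)$ count the points of the $n$-ball about $1$ that lie on a geodesic with the same endpoints as $\gamma$. By the ergodic theorem, the limits $\bar q=\lim q(\gamma(-n),\gamma(n))/2n$ and $\kappa=\lim N_n/2n\ge1$ exist almost everywhere. They depend only on the $G$-orbit of the unordered pair of endpoints. Let $\Omega\subset\partial^2G$ be the set of pairs joined by a geodesic through $1$. Unfolding gives
\[
\int_\Omega \bar q\,\kappa^{-1}\,d\mu_m=2\int\bar q\,dm=2m(q).
\]
Thus $m(q)$ depends only on $\mu_m$, and it descends to a continuous linear function on $\Curr(G)$. The same formula gives the value on $\eta_g$, and equivariance follows by density.

For injectivity, let $h$ be a symmetric function on $(G\cup\partial G)^2$ that is Lipschitz for a visual metric and vanishes where $(x|y)_1$ is large. Put $q_h(x,y)=\sum_gh(gx,gy)$. When $(x|z)_y\le\delta$, the contribution of $g$ to $q_h(x,z)-q_h(x,y)-q_h(y,z)$ decays exponentially in $d(g^{-1},y)$, and it vanishes unless $g^{-1}$ is near a geodesic from $x$ to $z$. So $q_h\in E$. We have $2\mu(q_h)=\int h\,d\mu$ for rational $\mu$, hence for all $\mu$, and these integrals separate currents.
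\end{proof}

\begin{lem}\label{close}
Let $P\le G$ be any subgroup. There is $C$ such that for every $g\in P$ some $g'\in P$ satisfies $\|[1,g]-\eta_{g'}\|\le C$.
\end{lem}

\begin{proof}
Otherwise there are $g_k\in P$ for which the best error tends to infinity, with $g_k\to\zeta$ and $g_k^{-1}\to\xi$ in $\partial G$. Some $u\in P$ has $u\zeta\ne\xi$. If not, $P$ fixes $\zeta=\xi$, so it is two-ended and fixes both of its ends, and then $g_k$ and $g_k^{-1}$ have different limits. Now $((g_ku)^{-1}|g_ku)_1$ is bounded. So the powers of $g_ku$ lie in order near a geodesic, and $\eta_{g_ku}=[1,g_k]+O(1)$, a contradiction.
\end{proof}

\subsection{Splittings of Hyperbolic Groups}

Let $\hG=\langle G,t\mid t^{-1}gt=\Phi(g)\rangle$ be the mapping torus. Trees are simplicial, with finitely many $G$-orbits of edges, and $G_v$, $\hG_v$ denote stabilizers. We use three standard facts.

\begin{itemize}
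\item[(S1)] If the edge stabilizers of a $G$-tree are finite or two-ended, then its vertex stabilizers are quasiconvex \cite{Bow1}.
\item[(S2)] (Accessibility \cite{Lin,GL2}.) Let $S_1,S_2,\dots$ be $G$-trees with finite edge stabilizers, such that every subgroup elliptic in $S_{i+1}$ is elliptic in $S_i$. Then the set of elliptic subgroups is eventually constant.
\item[(S3)] Let $\cH$ be a finite almost malnormal family of quasiconvex subgroups, and let $|g|_\cH$ be the word length after their elements are added to the generators. Then $G$ is hyperbolic relative to $\cH$ \cite{Bow2}. The vertices $x_0,\dots,x_k$ of a geodesic for $|\cdot|_\cH$ lie uniformly close to any geodesic of $G$ from $x_0$ to $x_k$ \cite[Lemma 8.8]{Hr}. Consequently $[x_0,x_k]=\sum[x_{i-1},x_i]+O(k)$, and every point $x$ of the latter geodesic has $|x_0^{-1}x|_\cH\lesssim1+k$.
\end{itemize}

\begin{prop}\label{jsj}
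Suppose that $G$ is one-ended. After passing to a power of $\varphi$, the group $\hG$ acts on a tree whose edge stabilizers in $G$ are two-ended, and each vertex $v$ is of one of two kinds.
\begin{itemize}
\item \emph{Fixed}: some $t_v\in Gt$ fixes $v$ and centralizes $G_v$.
\item \emph{Pseudo-Anosov}: $G_v$ has a subgroup of finite index, normal in $\hG_v$, that is the fundamental group of a compact surface on which $\varphi$ is pseudo-Anosov. The edges at $v$ correspond to the boundary components of the universal cover.
\end{itemize}
No two pseudo-Anosov vertices are adjacent.
\end{prop}

\begin{proof}
Take Bowditch's canonical JSJ tree \cite{Bow1}, or a point if $G$ is cocompact Fuchsian. A power of $\varphi$ is inner on each two-ended or rigid vertex group \cite{Lev}, \cite[Section 4]{GL1}. A Fuchsian vertex group has a characteristic surface subgroup of finite index. The canonical reduction system of the induced mapping class is invariant under the whole vertex group. Refine the tree along it and subdivide all edges. On each piece, a power of $\varphi$ is pseudo-Anosov or is inner on a normal subgroup of finite index. In the second case a further power is inner on the vertex group. Indeed, an automorphism that is trivial on this subgroup moves each element within a coset of the subgroup's centralizer, which is finite.
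\end{proof}

\begin{prop}\label{rtt}
Suppose that $G$ has infinitely many ends. There are a $G$-tree $S$, with finite edge stabilizers and no global fixed point, and a map $f\colon S\to S$ with $f(gx)=\Phi(g)f(x)$. The map $f$ is a quasi-isometry and sends vertices to vertices. It permutes the vertices with infinite stabilizer, and $G_{f(v)}=\Phi(G_v)$ for these. Either $f$ is a simplicial automorphism, or $f$ is an \emph{expanding train track}: for some invariant metric and some $\lambda>1$, each $f^n$ is injective on each edge and stretches it linearly by $\lambda^n$.
\end{prop}

\begin{proof}
By Lyman's theorem \cite[Theorem 1]{Ly}, $\varphi$ has a relative train track representative on a tree in the Stallings--Dunwoody deformation space. Consider the highest stratum that has an edge in the minimal subtree. It is not a zero stratum, since the minimal subtree is contained in its own image. Discard the higher strata, keep the component of the minimal subtree, and collapse the lower strata. This gives $S$ and $f$.

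If the stratum is exponentially growing, its edges never cancel in iterates of its edges. Then $f$ is an expanding train track for the Perron--Frobenius metric. Otherwise $f$ sends edges to edges and permutes their orbits. The inclusions $\Phi(G_e)\subset G_{f(e)}$ of finite groups are then equalities, so $f$ is bijective on edges and is an automorphism.

In both cases $\Phi$ sends elliptic subgroups to elliptic subgroups. By (S2), applied to the twists of $S$ by powers of $\Phi$, it permutes them. So $f$ has an equivariant coarse inverse, and $\Phi$ permutes the maximal infinite elliptic subgroups, which are the infinite vertex stabilizers.
\end{proof}

\section{Dynamics on Potentials}\label{spec}

\begin{prop}\label{qc}
Away from the unit circle, the spectrum of $\Phi$ on $E^*$ consists of isolated eigenvalues of finite algebraic multiplicity.
\end{prop}

\begin{proof}
It suffices to treat the operator $Uq=q\circ(\Phi\times\Phi)$ on the complexification of $E$. Fix $n$. Since $\Phi^n$ is a quasi-isometry, there is $R$ such that generators have images of length at most $R$, and such that $\Phi^ny$ is within $R$ of any center of $\Phi^nx,\Phi^ny,\Phi^nz$ whenever $(x|z)_y\le\delta$. The potentials that vanish on all pairs at distance at most $R$ form a closed subspace of finite codimension. On this subspace \eqref{tripod} gives
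\[
\|U^nq\|\le3\|q\| .
\]
The subspace depends on $n$, but the constant does not.

Given $|z|>1$, choose $n$ with $|z|^n>3$. Then $U^n-z^n$ has closed range and finite-dimensional kernel, hence so does its factor $U-z$. The region $|z|>1$ is connected and $U-z$ is invertible for large $|z|$. By Fredholm theory \cite[Chapter IV, \S5]{Kato}, the spectrum in this region consists of isolated eigenvalues of finite multiplicity. Applying this to $\Phi^{-1}$ handles $|z|<1$.
\end{proof}

\section{Dynamics in the Mapping Torus}\label{torus}

\subsection{Strands}
Call $Gt^n$ the \emph{level} $n$ of $\hG$. For $x,x'$ on one level put $d(x,x')=|x^{-1}x'|$ and $[x,x']=[1,x^{-1}x']$. Left multiplication by $\hG$ permutes the levels and preserves both quantities.

A \emph{strand} of \emph{type} $a\in Gt$ is a coset $y=x\langle a\rangle$. It has one point $y_n$ on each level, and $y_{n+1}=y_na=\alpha y_n$, where $\alpha=xax^{-1}$ is the \emph{generator} of $y$. A \emph{pair} $\sigma=(y,y')$ of strands has \emph{sections} $\sigma_n=[y_n,y'_n]$. If the types are $a,a'$, then $g_n:=y_n^{-1}y_n'$ satisfies
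\begin{equation}\label{rec}
g_{n+1}=(a^{-1}t)\,\Phi(g_n)\,(t^{-1}a').
\end{equation}
An \emph{$\fa$-pair} is a pair with types in a finite set $\fa\subset Gt$. By \eqref{rec}, such pairs satisfy $1+|\sigma_{n+1}|\asymp1+|\sigma_n|$, and for some $\Lambda$ we have $\big||\sigma_n|-|\Phi^ng_0|\big|\lesssim\Lambda^{|n|}$.

To \emph{displace} a strand is to multiply it on the right by an element from a fixed finite subset of $G$. This keeps the generator and changes sections by $O(1)$. To \emph{pass to a power} is to replace $t$ and all types by their $p$-th powers, keeping the levels in $p\Z$.

A \emph{model} is a sequence $P(k)=|k|^{s_\pm}\eta_\pm$ for $\pm k\ge0$. Here $s_\pm\ge1$ are integers, and $\eta_\pm$ are nonzero finite sums of $\varphi$-fixed rational currents. Put $\widehat P(k)=(1+|k|)^{s_\pm}$ and $P'(k)=\widehat P(k)/(1+|k|)$.

\begin{defn}
Fix a finite set $\cE$ of models and constants $C$ and $\theta<1$. A sequence $(\xi_n)_{n\in\Z}$ in $E^*$ has an \emph{expansion of weight $w$} if there are $v\in E^*$ and coefficients $c(P,m)\ge0$, for $P\in\cE$ and $m\in\Z$, such that for all $n$
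\begin{align}
\Big\|\xi_n-v-\sum c(P,m)P(n-m)\Big\|&\le C\sum c(P,m)P'(n-m),\label{T1}\\
\sum c(P,m)\widehat P(n-m)&\le C(w+|\xi_n|).\label{T2}
\end{align}
A pair is \emph{parallel} if its two generators are equal, in which case $\sigma_n$ is constant. It is \emph{tame} if it is parallel, or if $(\sigma_n)$ has an expansion of weight $1$ with integer coefficients, not all zero. It \emph{flares} if for all $n$ and all $M\ge0$
\[
\Sigma_M(\sigma,n):=\sum_{|j|\le M}(1+|\sigma_{n+j}|)\ge C^{-1}\theta^{-M}.
\]
We abbreviate $\Sigma_M(\sigma,0)$ to $\Sigma_M(\sigma)$. A current $\mu$ is \emph{tame} if $(\varphi^n\mu)$ has an expansion of weight $0$. Let $\cT$ be the closed cone spanned by the tame rational currents.
\end{defn}

These notions are invariant under $\hG$. Up to changing $\cE$, $C$ and $\theta$, they persist under displacing and under passing to a power. Expansions can be added, so the tame currents form a convex cone.

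\begin{lem}\label{limit}
Every current in $\cT$ is tame. If $y$ is a strand, $g\in G$, and $(y,g^ky)$ is tame for all $k$, then $\eta_g$ is tame.
\end{lem}

\begin{proof}
We have $(y,g^ky)_n/k\to\varphi^n\eta_g$. So in both cases we are given sequences with expansions $(v_k,c_k)$, of weights tending to $0$, which converge weak* to $(\varphi^n\mu)$ for each $n$. By \eqref{T2}, the sums $\sum c_k\widehat P(-m)$ are bounded. Pass to a subsequence with $c_k\to c$ pointwise. Fatou's lemma gives \eqref{T2} for $c$.

For fixed $n$, both $P'(n-m)$ and $\|P(n-m)-P(-m)\|$ are $o(\widehat P(-m))$ as $|m|\to\infty$. Hence $\sum c_kP'(n-m)$ and $\sum c_k(P(n-m)-P(-m))$ converge to the corresponding sums for $c$. The elements $v_k+\sum c_kP(-m)$ are bounded by \eqref{T1}. If $v'$ is a weak* accumulation point of them, then \eqref{T1} holds in the limit with $v=v'-\sum cP(-m)$.
\end{proof}

\begin{defn}
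We call $\hG$ \emph{controlled} if the following two statements hold, each after passing to a power and for suitable $\cE$, $C$, $\theta<1$ and $\Lambda$.
\begin{itemize}
\item[(a)] For each finite $\fa\subset Gt$, every $\fa$-pair is tame or flares. The power and the constants may depend on $\fa$.
\item[(b)] For all $g\in G$ and $M\ge0$, $\ \dist([1,g],\cT)\le C\big(\Lambda^M+\theta^M\sum_{|j|\le M}|\Phi^jg|\big)$.
\end{itemize}
\end{defn}

Both statements persist under further powers. Statement (b) does not depend on the representative $\Phi$, since changing it alters $|\Phi^jg|$ by at most an exponential in $|j|$. Suppose that $K\le G$ is quasiconvex and is normalized by an element of $Gt$, giving a mapping torus $\widehat K\le\hG$. Restriction of potentials to $K$ is bounded, and lengths in $K$ and $G$ are comparable. So tameness, flaring and upper bounds on the distance to $\cT$ pass from $K$ to $G$. We use this without further comment, enlarging $\cE$ and $C$ finitely many times.

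\begin{lem}\label{cost}
\begin{enumerate}
\item If every $\fa$-pair is tame or flares, then tame $\fa$-pairs satisfy $\dist(\sigma_0,\cT)\lesssim1$.
\item If \textup{(b)} holds, there is $\theta<1$ such that flaring $\fa$-pairs satisfy $1+\dist(\sigma_0,\cT)\lesssim\theta^M\Sigma_M(\sigma)$ for all $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An $\fa$-pair is tame exactly when $|\sigma_n|$ is polynomially bounded on $\Z$. This is a $G$-invariant equivalence relation on the strands with types in $\fa$, which form finitely many $G$-orbits. So there are finitely many orbits of classes, and the stabilizer $P\le G$ of a class has finitely many orbits on it. Choose a strand $y$ in one class from each orbit. A tame pair then has $\sigma_0=[1,g]+O(1)$ with $g$ in one of these finitely many groups $P$. By Lemma \ref{close}, $\sigma_0=\eta_{g'}+O(1)$ with $g'\in P$. All the pairs $(y,g'^ky)$ are tame, so $\eta_{g'}$ is tame by Lemma \ref{limit}.

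(2) We have $\Sigma_M(\sigma)\gtrsim\theta_1^{-M}$ for some $\theta_1<1$. Apply (b) to $g_0$ with $\lfloor\epsilon M\rfloor$ in place of $M$. After increasing $\Lambda$ this gives $\dist(\sigma_0,\cT)\lesssim\Lambda^{\epsilon M}+\theta^{\epsilon M}\Sigma_M(\sigma)$. Now choose $\epsilon\in(0,1)$ with $\Lambda^\epsilon\theta_1<1$.
\end{proof}

\begin{lem}\label{elem}
If $G$ is finite or two-ended, then $\hG$ is controlled.
\end{lem}

\begin{proof}
Since $\Out(G)$ is finite, after passing to a power and changing $\Phi$ we may assume that $t$ is central. Let $\langle c\rangle$ be a trivial or infinite cyclic normal subgroup of finite index in $G$. After a further power, all generators have the form $c^it$ with $i$ bounded. A pair is then parallel, or $\sigma_n=|i-i'|\,|n-m|\,\eta_c+O(1)$ for some $m\in\Z$. So all pairs are tame, and (b) follows from Lemma \ref{cost}(1).
\end{proof}

\subsection{Invariant Trees}

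\begin{prop}\label{tree}
Suppose that for each finite $\fa$, after passing to a power, $\hG$ acts on a bipartite tree $S$ with at least one edge, with vertex set $V_0\sqcup V_1$ and quasiconvex vertex stabilizers in $G$, such that:
\begin{itemize}
\item[(i)] the groups $G_w$, $w\in V_0$, have pairwise finite intersections, and each $\hG_w$ is controlled;
\item[(ii)] each $v\in V_1$ is fixed, together with its neighbors, by an element $t_v\in Gt$ that centralizes $G_v$;
\item[(iii)] each elliptic element of $\fa$ fixes a vertex of $V_0$.
\end{itemize}
Then $\hG$ is controlled.
\end{prop}

\begin{proof}
Choose the $t_v$ equivariantly, and choose representatives of the orbits of vertices. For a vertex $u$ with representative $u_0$, put $X_u=\{x\in\hG\mid xu_0=u\}$. It meets each level in a uniformly quasiconvex set. If $u$ and $u'$ are adjacent, then $X_u$ and $X_{u'}$ come uniformly close on each level. Fix a representative $o\in V_0$, and call $xo$ the \emph{position} of $x\in\hG$.

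Let $w\neq w'$ be neighbors of $v\in V_1$. By (i), on level $0$ the nearest point projection of $X_{w'}$ to $X_w$ is uniformly bounded. By quasiconvexity it lies near $X_v$. Choose a point $z$ in it and define the \emph{marker} $z(w,w')=\langle t_v\rangle z$. This strand lies in $X_w$ and follows the projection on every level, since $t_v$ fixes $w$ and $w'$. Its type $z^{-1}t_vz$ lies in a finite set, because $z$ is near $X_v$ and $t_v$ centralizes $G_v$. The markers of a path $w_0,v_1,w_1,\dots,v_k,w_k$ in $S$ are
\[
z(w_0,w_1),\ z(w_1,w_0),\ z(w_1,w_2),\ \dots,\ z(w_k,w_{k-1}).
\]

\begin{claim*}
If $x\in X_{w_0}$ and $x'\in X_{w_k}$ are on the same level, then a geodesic from $x$ to $x'$ passes uniformly close to these markers, in order, and $k\lesssim1+d(x,x')$.
\end{claim*}
\noindent Consecutive points of the geodesic have positions a bounded distance apart. This bounds $k$, and it forces the geodesic to pass near $X_{w_1},\dots,X_{w_{k-1}}$ in order. Between $X_{w_{i-1}}$ and $X_{w_i}$ it passes near the two mutual projections. This proves the Claim.

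\emph{Step 1: two strands with elliptic generators.} By (iii), after displacing, $y\subset X_{w_0}$ and $y'\subset X_{w_k}$. The markers cut $\sigma=(y,y')$ into $2k+1$ pairs $\tau$, its \emph{pieces}. Each piece is parallel or lies in some $X_w$. So by (i), after passing to a power, each piece is tame or flares. The Claim gives
\begin{equation}\label{pieces}
\sum_\tau(1+|\tau_n|)\lesssim1+|\sigma_n| .
\end{equation}
It also shows that if we cut $\sigma$ at any $N$ of its markers, then $\sigma_n$ is the sum of the resulting sections up to $O(N)$.

If some piece flares, so does $\sigma$. If all pieces are parallel, so is $\sigma$. In the remaining case, merge each maximal run of parallel pieces into one parallel pair. The number of cuts left is at most twice the number of non-parallel pieces, and each such piece contributes at least $1$ to the sum on the right of \eqref{T1}. Adding the expansions and using \eqref{pieces} shows that $\sigma$ is tame.

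\emph{Step 2: the generator $\alpha$ of $y$ has an axis $A$.} Let $\beta$ be the generator of $y'$. Let $A'$ be its axis, or the vertex assigned to $y'$ in Step 1 if $\beta$ is elliptic. The position of $y'_n$ stays near $A'$.

Suppose that $A=A'$. By (i), the stabilizer of $A$ in $G$ is elementary. After displacing, both strands lie in one coset of the $\hG$-stabilizer of one of finitely many axes, and Lemma \ref{elem} applies.

Suppose that $A\neq A'$. Then the projection of $A'$ to $A$ is uniformly bounded. Indeed, let $k_0$ bound the orders of finite subgroups of $G$. If two axes overlap in a long segment, the commutators $[\alpha^i,\beta]\in G$, $0\le i\le k_0$, all fix two common vertices of $V_0$. By (i) two of them coincide. So $\beta$ commutes with a nontrivial power of $\alpha$, and $A=A'$.

Up to $\hG$ there are finitely many choices of $y$. Index the markers $z^i$ of $A$ so that $\alpha z^i=z^{i+L}$. Then $y_n$ stays near $z^{nL}_n$. After translating by a power of $\alpha$, we may assume that $A'$ projects near the vertex of $A$ that carries $z^0$. Put $\rho^l=(z^l,z^{l+1})$ for $0\le l<L$, and $r_n=\sum_l\rho^l_n$. Since $(z^{jL+l},z^{jL+l+1})_n=\rho^l_{n-j}$, the Claim gives
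\[
(y,z^0)_n=\sum_{j=1}^nr_j+O(1+n)\quad(n\ge0),\qquad (y,z^0)_n=\sum_{j=n+1}^0r_j+O(1-n)\quad(n\le0).
\]
There are three cases.
\begin{itemize}
\item Some $\rho^l$ flares. By \eqref{pieces}, $1+|(y,z^0)_n|$ dominates the sum of the $|r_j|$ above, so $(y,z^0)$ flares.
\item All $\rho^l$ are tame and one is not parallel. Then $r_j=Q(j)+O(Q'(j))$ for a model $Q$. Summing gives $(y,z^0)_n=P(n)+O(P'(n))$ for a model $P$ whose degrees are one higher.
\item All $\rho^l$ are parallel. Then $z^0$ and $\alpha z^0$ have the same generator $\gamma$, which therefore commutes with $\alpha$. The element $g=\alpha^{-1}\gamma\in G$ has infinite order, $\eta_g$ is fixed by $\varphi$, and $(y,z^0)_n=P(n)+O(1)$ with $P(n)=|n|\eta_g$.
\end{itemize}
In the last two cases $P'(n)\asymp1+|r_n|$.

There is a bounded $B$ such that, when $\pm n$ exceeds some constant, the path between the positions of $y_n$ and $y'_n$ contains the part of $A$ carrying the markers from $z^{\pm B}$ to $z^{\pm(B+L)}$. For these $n$, a geodesic from $y_n$ to $y'_n$ passes near those markers. For the other $n$, the point $z^0_n$ is near $y_n$ and $r_n$ is bounded. Hence for all $n$
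\[
(y_n|y_n')_{z^0_n}\lesssim1+|r_n|\lesssim1+|\sigma_n| .
\]
It follows that
\[
\sigma_n=(y,z^0)_n+(z^0,y')_n+O(1+|r_n|),\qquad |(y,z^0)_n|+|(z^0,y')_n|\lesssim1+|\sigma_n| .
\]
So $\sigma$ flares if $(y,z^0)$ or $(z^0,y')$ does, and it is tame if both are tame. The strand $z^0$ has an elliptic generator. Thus $(z^0,y')$ is covered by Step 1, after one more application of Step 2 if $\beta$ has an axis. This proves (a).

\emph{Step 3: proof of \textup{(b)}.} Choose $a\in Gt$ fixing $o$, and let $\sigma$ be the pair of strands of type $a$ through $1$ and $g$. By Step 1, each maximal run of tame pieces of $\sigma$ merges into a tame pair. There is at most one more such run than there are flaring pieces. Apply Lemma \ref{cost}(1) in $G$ to the runs, and Lemma \ref{cost}(2) in the groups $G_w$ to the flaring pieces. With \eqref{pieces} this gives
\[
\dist(\sigma_0,\cT)\lesssim1+\theta^M\sum_{\tau\text{ flaring}}\Sigma_M(\tau)\lesssim1+\theta^M\Sigma_M(\sigma),
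\]
which implies (b).
\end{proof}

\subsection{Expanding Actions}

\begin{prop}\label{expand}
Let $\hG$ act on a metric space $T$, with $G$ acting isometrically with finitely many orbits, and with $t^{-1}$ multiplying distances by $\lambda>1$. Suppose that the groups $G_e$, $e\in T$, are quasiconvex with pairwise finite intersections, and that their mapping tori are controlled. Let $\cH$ consist of the stabilizers of orbit representatives, fix $o\in T$, and put $\ell(g)=d_T(o,go)$. Suppose that there are $\theta<1$ and a subadditive function $J\colon G\to\mathbb R_{\ge0}$ with
\[
J(\Phi g)\le\theta J(g)+O(1),\qquad |g|_\cH\lesssim1+\ell(g)+J(g).
\]
Then $\hG$ is controlled.
\end{prop}

\begin{proof}
Pass to a power that preserves each $G$-orbit in $T$, and define the cosets $X_e$ as in the previous proof. For an $\fa$-pair, \eqref{rec} gives $\ell(g_{n+1})\ge\lambda\ell(g_n)-O(1)$ and $J(g_{n+1})\le\theta J(g_n)+O(1)$. Both $\ell(g)$ and $J(g)$ are $\lesssim1+|g|$. Taking $\theta\ge\lambda^{-1}$, we obtain
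\begin{equation}\label{rel}
|g_n|_\cH\le C_1\big(1+\theta^M(|\sigma_{n+M}|+|\sigma_{n-M}|)\big)\qquad(M\ge0).
\end{equation}

We first prove (b). Put $k=|g|_\cH$. By (S3), $[1,g]=\sum_{i\le k}[1,h_i]+O(k)$, where each $h_i$ is a generator or lies in a member of $\cH$. Applying $\Phi^j$ and evaluating on $d$ gives $\sum_i|\Phi^jh_i|\le|\Phi^jg|+O(\Lambda^{|j|}k)$. Statement (b) for the members of $\cH$, with $\lfloor\epsilon M\rfloor$ in place of $M$, now gives, after increasing $\Lambda$ and $\theta$,
\[
\dist([1,g],\cT)\lesssim\Lambda^{\epsilon M}(1+k)+\theta^{\epsilon M}\sum_{|j|\le M}|\Phi^jg| .
\]
Bound $k$ by \eqref{rel} for strands of type $t$, and choose $\epsilon$ with $\Lambda^\epsilon\theta<1$. This proves (b).

For (a), note that an element of $Gt$ fixes at most one point of $T$. If the generators $\alpha,\beta$ of a pair fix a common point $e$, then after displacing both strands lie in $X_e$, and the hypothesis on $\hG_e$ applies. From now on we consider only pairs whose generators have no common fixed point.

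\begin{claim*}
There is $M_0$ such that if $|g_j|_\cH\le2C_1$ for all $|j|\le M_0$, then $|g_0|\le M_0$.
\end{claim*}
\noindent Suppose not. Take a sequence of counterexamples with $M_0\to\infty$, with fixed types and with $y_0=1$. Spelling $g_0$ by a relative geodesic and passing to a subsequence, we get $g_0=u_0h_1u_1\cdots h_ru_r$. Here $r\ge1$, the $u_i$ are constant along the sequence, $h_i\in G_{c_i}\in\cH$, and $|h_i|\to\infty$. Put $e_i=u_0h_1\cdots u_{i-1}c_i\in T$.

By (S3), a geodesic from $y_0$ to $y_0'$ passes near two points of $X_{e_i}$ whose distance tends to infinity. Fix $j\ge0$. Right multiplication by $t^j$ is a quasi-isometry from level $0$ to level $j$. So the same holds for a geodesic from $y_j$ to $y'_j$, with a constant depending on $j$. By quasiconvexity, far enough along the sequence this geodesic passes within a distance of $X_{e_i}$ that is independent of $j$. Since $|g_j|_\cH\le2C_1$, (S3) now gives
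\[
d_T(y_jo,e_i)\lesssim\lambda^{-j},\qquad d_T(y'_jo,e_i)\lesssim\lambda^{-j},
\]
with constants independent of $j$. The distances $d_T(e_i,e_{i+1})=d_T(c_i,u_ic_{i+1})$ are constant along the sequence and $j$ is arbitrary, so $e_1=\dots=e_r$. The point $e_1$ is also constant along the sequence, so $\alpha^jo=y_jo\to e_1$ and $\alpha$ fixes $e_1$. Symmetrically, $\beta$ fixes $e_r$. This contradiction proves the Claim.

By the Claim and the pigeonhole principle, there is $M_1$ with the following property. If $|g_j|_\cH\le2C_1$ on an interval of length $M_1$, then $g_j=g_{j+k}$ for some $j$ and some $0<k\le M_1$. This equality means $\alpha^k=\beta^k$, so all such pairs become parallel after passing to a single power. Every other pair has $|g_j|_\cH>2C_1$ somewhere in each interval of length $M_1$, and it flares by \eqref{rel}.
\end{proof}

\section{Dynamics on Surfaces and Train Tracks}\label{tt}

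\begin{prop}\label{oneend}
If $\hG$ acts on a tree $S$ as in Proposition \ref{jsj}, then $\hG$ is controlled.
\end{prop}

\begin{proof}
We may assume that $G$ is non-elementary. We induct on the number of orbits of pseudo-Anosov vertices.

Suppose that there are none, and fix $\fa$. After passing to a power, each elliptic $a\in\fa$ has the form $gt_v$, where $g\in G_v$ is trivial or of infinite order. Let $V_0$ be the set of maximal two-ended subgroups of $G$ that contain an edge stabilizer or a conjugate of one of these nontrivial elements $g$. If this set is empty, use any one conjugacy class of maximal two-ended subgroups. Let $V_1$ be the vertex set of $S$, and join $w\in V_0$ to $v\in V_1$ when $w\cap G_v$ is infinite. The vertices joined to a given $w$ span a subtree of $S$, and each edge of $S$ lies in exactly one of these subtrees. So we obtain a bipartite tree, a variant of the tree of cylinders. Since $t_v$ centralizes $G_v$, it fixes the neighbors of $v$. Proposition \ref{tree} applies, by (S1) and Lemma \ref{elem}.

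Now let $v$ be a pseudo-Anosov vertex. Let $Y$ be the universal cover of its surface, with each boundary component collapsed to a point. Give $Y$ the singular flat metric defined by the two invariant measured foliations. A power of $\varphi$ centralizes the finite group of mapping classes induced by $G_v$, so this group preserves both foliations. Hence $\hG_v$ acts on $Y$ by affine maps, and $G_v$ acts isometrically and cocompactly.

Form a space $Z$ from $S$ as follows. Replace each vertex of the orbit $Gv$ by a copy of $Y$. Collapse each component of $S\setminus Gv$ to a point, identified with the adjacent collapsed boundary components. Let $T\subset Z$ be the set of these points, or the set of singular points if the surface is closed. The transverse measures define $G$-invariant pseudometrics $d_\pm$ on $Z$, which $t^{-1}$ multiplies by $\lambda^{\pm1}$. The foliations have no saddle connections, so $d_+$ is a metric on $T$.

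The stabilizer of a point of $T$ is finite, or is the stabilizer of a component of $S\setminus Gv$. In the second case it is quasiconvex by (S1), and its mapping torus is controlled by induction. Two such stabilizers have finite intersection, since the intersection preserves two boundary components of one surface piece. Finally, $G$ acts cocompactly on the length space $Z$, and properly away from $T$. So the \v Svarc--Milnor argument gives, for $o\in T$,
\[
|g|_\cH\lesssim1+d_Z(o,go)\le1+d_+(o,go)+d_-(o,go).
\]
Proposition \ref{expand} applies with $d_T=d_+$ and $J(g)=d_-(o,go)$.
\end{proof}

Next, let $f\colon S\to S$ be an expanding train track as in Proposition \ref{rtt}. Write $\overline{xy}$ for the path from $x$ to $y$ in $S$, and $f^n_\#$ for the tightened image of a path. A path is \emph{legal} if every $f^n$ is injective on it, and a turn is legal if a short path crossing it is. Since $f$ is a quasi-isometry, it has bounded cancellation. Summing a geometric series gives $C_0$ with
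\begin{equation}\label{bcc}
d_S(f^ny,f^n_\#\overline{xz})\le C_0\lambda^n\qquad\text{for }y\in\overline{xz}.
\end{equation}
Put $d_\infty(x,y)=\lim\lambda^{-n}d_S(f^nx,f^ny)$. Since edge stabilizers are finite, we have:
\begin{itemize}
\item[(F)] For each $n$, only finitely many $G$-orbits of pairs of edges have $f^n$-images that share an edge.
\end{itemize}
Call a point, direction or path \emph{periodic} if its $G$-orbit is periodic. Along a periodic orbit of points or directions, $\Phi$ maps each stabilizer onto the next. This holds by counting for finite stabilizers and by Proposition \ref{rtt} for infinite ones. So $f$ is bijective on periodic points and on periodic directions. Every direction at a vertex becomes periodic in bounded time, so illegal turns degenerate in bounded time. By (F), they form finitely many orbits.

A \emph{V-path} consists of two legal branches of equal length that meet in an illegal turn, the \emph{tip}. Its endpoints are required to be at $d_\infty$-distance zero and not to be identified by any $f^n$. The map $f_\#$ sends V-paths to V-paths. Branches have length at most $C_0$ by \eqref{bcc}. They have length at least some $\epsilon>0$, since the tip degenerates in bounded time. It follows that the two points at distance $s$ from the endpoints are identified by $f^n$ as soon as $\lambda^ns>C_0$. In particular, two V-paths with the same tip inside one path are equal.

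\begin{lem}\label{finite}
There is a finite set of $G$-orbits of V-paths that contains $f^n_\#\rho$ for every V-path $\rho$ and all large $n$.
\end{lem}

\begin{proof}
Consider a turn crossed by a branch of a V-path at distance at least $\epsilon/\lambda$ from the endpoint. A fixed power of $f$ identifies a short segment just beyond this turn with a segment of the other branch. By (F), such turns lie in a finite set $\Theta$ of orbits. A turn closer to the endpoint moves away from it by the factor $\lambda$ at each step, and it cannot be cancelled before reaching distance $\epsilon/\lambda$. So every turn in a branch has an iterate in $\Theta$.

For large $n$, each branch of $f^n_\#\rho$ lies in the $f^n$-image of one edge. Each turn in it is then an iterate of a turn crossed by the $f$-image of an edge, and the latter turns form finitely many orbits. The forward orbit of a turn, modulo $G$, is finite or injective. In both cases only finitely many of its terms have a later iterate in $\Theta$. So the turns of $f^n_\#\rho$ lie in a fixed finite set of orbits. Since lengths are bounded and edge stabilizers are finite, the smallest edge path containing $f^n_\#\rho$ also lies in a fixed finite set of orbits. This edge path determines the V-path.
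\end{proof}

Thus every V-path is eventually periodic, and there are finitely many orbits of periodic V-paths. Call these \emph{Nielsen paths}, and subdivide $S$ at their endpoints. A path is \emph{split} if it is a concatenation, with legal turns, of \emph{units}, each an edge or a Nielsen path. The map $f_\#$ preserves split paths. The $d_\infty$-distance between the ends of a split path is the total length of its edge units. A \emph{string} is a split path with no edge units.

\begin{lem}\label{split}
Every edge path has a split iterate. Moreover, there is $M$ such that $f^M_\#\overline{xz}$ is split whenever $\overline{yx}$ and $\overline{yz}$ are split.
\end{lem}

\begin{proof}
The number of illegal turns does not increase under $f_\#$, so we may assume that it is constant. Then no maximal legal segment is ever cancelled entirely. The points that are eventually cancelled at a given illegal turn form the interior of a V-path, and these interiors are disjoint. By Lemma \ref{finite} these V-paths eventually become Nielsen paths, and then the path is split.

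Next we show that edge paths of bounded length become split in bounded time. Suppose not, and take a sequence of such paths that need longer and longer times. After passing to a subsequence, the orbit of each turn is constant or leaves every finite set. Turns of the second kind occur at vertices with infinite stabilizer. Cutting at them leaves subpaths which, after a further subsequence, lie in fixed orbits. These are all split at some time $M$. A subpath between two cuts has nondegenerate image, since $f$ is injective on vertices with infinite stabilizer. At a cut $v$, the images of the adjacent subpaths form, up to translation, a turn $(D,\Phi^M(g_k)D')$. Here $D,D'$ are fixed directions and $g_k\in G_v$ leaves every finite set. This turn is legal for large $k$. So the whole path is split at time $M$, a contradiction.

Finally, let $\overline{yx}$ and $\overline{yz}$ be split. Move $y$ to their last common division point. Let $O_n$ be the common initial segment of their $f^n_\#$-images. The two original paths share no Nielsen unit. Neither do their images, because $f$ is injective on periodic vertices. An illegal turn in $O_n$ at distance more than $C_0$ from its far end would be the tip of a common Nielsen unit, so there is no such turn. In particular, a vertex of $O_0$ at distance more than $2C_0$ from its far end is a common division point. So $O_0$ has bounded length, and by \eqref{bcc} the length of $O_n$ is $O(\lambda^n)$.

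If $O_n$ contains the image of the first $k$ units of either path, then the length bound limits the number of edges among these units, and the statement about illegal turns limits the number of Nielsen paths. So there is a uniform $k$ for which this never happens. Let $x',z'$ be the division points after $k$ units, or the endpoints if there are fewer units. Then $f^n_\#\overline{xz}$ is the concatenation of the tightened images of $\overline{xx'}$, $\overline{x'z'}$ and $\overline{z'z}$, with legal turns between them. The outer two are split, and $\overline{x'z'}$ has bounded length, so the previous paragraph applies.
\end{proof}

\begin{prop}\label{train}
If the mapping tori of the vertex groups of $S$ are controlled, then $\hG$ is controlled.
\end{prop}

\begin{proof}
The group $\hG$ acts on the periodic vertices, with $t^{-1}$ acting as $f$. Let $T$ be their quotient by the relation $d_\infty=0$. We check the hypotheses of Proposition \ref{expand}, passing to powers as needed.

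Let $e\in T$ be a class, and let $S_e\subset S$ be its convex hull. The path between two vertices of $e$ has an iterate that is a string, by Lemma \ref{split}. Since $f_\#$ is bijective on Nielsen paths, the path is itself a string. Its division points lie in $e$ and its other points do not. Call the components of $S_e\setminus e$ \emph{blocks}. Any two boundary vertices of a block are joined by a single Nielsen path. Only finitely many Nielsen paths begin with a given edge, so each block is finite. There are finitely many orbits of Nielsen paths, so $G_e$ acts cocompactly on $S_e$.

The group $G_e$ is quasiconvex. To see this, assign to each edge of $S$ a finite subset of $G$, equivariantly. A geodesic between points of $G_e$ passes, in order, near the sets assigned to the edges of a path in $S_e$. These sets lie near $G_e$. Two consecutive ones are close together, or lie near one coset in $G_e$ of a quasiconvex vertex group.

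If $e$ is a single vertex, then $\hG_e$ is controlled by hypothesis. Otherwise $\hG_e$ acts on the bipartite tree with $V_0=e$ and $V_1$ the set of blocks. Blocks have finite valence and finite stabilizers in $G$, so (ii) and (iii) of Proposition \ref{tree} hold after passing to a power. Hence $\hG_e$ is controlled.

Suppose that $G_e\cap G_{e'}$ is infinite, and take $g$ of infinite order in it. If $g$ is elliptic in $S$, its unique fixed vertex lies in $S_e\cap S_{e'}$ and in no block, so $e=e'$. Otherwise its axis is a bi-infinite string for both $e$ and $e'$. An illegal turn on the axis is the tip of the same Nielsen path in both strings, so again $e=e'$.

Fix a periodic vertex $o$. Let $J(g)$ be the least number of split paths in a chain from $o$ to $go$. This function is subadditive, and Lemma \ref{split} gives $J(\Phi^Mg)\le J(g)/2+O(1)$. The path from $o$ to $go$ is a concatenation of at most $J(g)$ subpaths of split paths. Each of these is split once boundedly many edges are removed from its ends. By \eqref{bcc}, the sum of the $d_\infty$-distances between their ends is at most $d_\infty(o,go)+O(J(g))$. So the path is a concatenation of $O(J(g)+d_\infty(o,go))$ edges and strings. The ends of a string lie in one class, and each infinite vertex stabilizer lies in some $G_e$. Hence $|g|_\cH\lesssim1+d_\infty(o,go)+J(g)$.
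\end{proof}

\begin{thm}\label{control}
The mapping torus of every automorphism of a hyperbolic group is controlled.
\end{thm}

\begin{proof}
Suppose that $\hG$ is not controlled. By Lemma \ref{elem} and Propositions \ref{jsj} and \ref{oneend}, $G$ has infinitely many ends. Take $f\colon S\to S$ from Proposition \ref{rtt}. Some vertex group of $S$ has a mapping torus that is not controlled. This follows from Proposition \ref{train} if $f$ is expanding. If $f$ is an automorphism, it follows from Proposition \ref{tree}, applied to the barycentric subdivision of $S$ with $V_1$ the set of midpoints. Repeat the argument with this vertex group, which is hyperbolic by (S1). Refining the tree at each stage gives an infinite sequence of splittings over finite groups with strictly fewer elliptic subgroups each time. This contradicts (S2).
\end{proof}

\section{Dynamics on the Space of Geodesic Currents}\label{final}

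Let $G$ be non-elementary. The sets $H_0(\varphi)$ and $W_\pm$ do not change when we pass to a power, so by Theorem \ref{control} we may assume that (b) holds for $\varphi$. Apply (b) to $g^k$, divide by $k$, and let $k\to\infty$. This gives, for some $\theta_0<1$ and all rational $\mu$,
\begin{equation}\label{err}
\dist(\mu,\cT)\lesssim\theta_0^M\sum_{|j|\le M}|\varphi^j\mu|\qquad(M\ge0).
\end{equation}
The inequality extends to all currents, because bounded closed subsets of $\cT$ are compact and the norm is weak* lower semicontinuous.

By Proposition \ref{qc} we can choose $\theta<1$, with $\theta_0<\theta^6$, so that $\Phi$ has no spectrum on the circles of radii $\theta^{\pm1}$. We obtain an invariant decomposition
\[
E^*=B^s\oplus B^c\oplus B^u
\]
according to whether the spectrum lies inside, between or outside these circles. The spaces $B^s$ and $B^u$ are finite-dimensional. For $n\ge0$, the norms of $\Phi^n|B^s$ and $\Phi^{-n}|B^u$ are $O(\theta^n)$, and the norms of $\Phi^{\pm n}|B^c$ are $o(\theta^{-n})$. Tame currents grow polynomially in both directions, so they lie in $B^c$.

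\begin{lem}\label{shadow}
For every current $\mu$ and every $n\ge0$ there is $\rho\in\cT$ with
\[
\|\varphi^j\mu-\varphi^j\rho\|\lesssim\theta^j|\mu|+\theta^{n-j}|\varphi^n\mu|\qquad(0\le j\le n).
\]
\end{lem}

\begin{proof}
Put $L=|\mu|+|\varphi^n\mu|$ and $m=\lfloor n/2\rfloor$. For $0\le j\le n$, the components of $\varphi^j\mu$ in $B^s$, $B^u$ and $B^c$ are $O(\theta^j|\mu|)$, $O(\theta^{n-j}|\varphi^n\mu|)$ and $O(\theta^{-n}L)$. Apply \eqref{err} to $\varphi^m\mu$ with $M=m$. Since $\cT$ is invariant, there is $\rho\in\cT$ with $\|\varphi^m\mu-\varphi^m\rho\|\lesssim(n+1)\theta^{2n}L$. The $B^c$-component of $\varphi^j\mu-\varphi^j\rho$ is then $O((n+1)\theta^{3n/2}L)=O(\theta^nL)$. Its other two components are those of $\varphi^j\mu$.
\end{proof}

\begin{lem}\label{tame}
\begin{enumerate}
\item A tame current $\rho$ satisfies $|\varphi^j\rho|\lesssim|\rho|+|\varphi^n\rho|$ for $0\le j\le n$.
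\item Either $\rho$ is fixed, or for some $s\ge1$ that is a degree of a model, $\varphi^n\rho/n^s$ converges to a nonzero sum of fixed rational currents.
\item If $\rho_k$ are tame, $\rho_k\to0$, and $\varphi^{n_k}\rho_k$ is bounded, then $\varphi^{n_k}\rho_k$ accumulates only in the cone spanned by the currents $\eta_\pm$ of the models in $\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{T1} and \eqref{T2} at time $0$, we have $\|v\|\lesssim|\rho|$. Each $\widehat P$ decreases and then increases, so $\widehat P(j-m)\le\widehat P(-m)+\widehat P(n-m)$. Now use \eqref{T1} at time $j$ and \eqref{T2} at times $0$ and $n$.

(2) If all coefficients vanish, then $\varphi^n\rho=v$ for all $n$. Otherwise let $s$ be the largest forward degree $s_+$ of a model with a nonzero coefficient. For such models $\widehat P(n-m)\lesssim n^s\widehat P(-m)$ when $n\ge1$, and $\sum c(P,m)\widehat P(-m)<\infty$. By dominated convergence in \eqref{T1}, $\varphi^n\rho/n^s$ tends to the sum of $c(P,m)\eta_+$ over the models with $s_+=s$.

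(3) Both $\|v_k\|$ and $\sum c_k(P,m)$ are $O(|\rho_k|)$, so they tend to $0$. For every $\epsilon>0$ there is $C_\epsilon$ with $P'\le\epsilon\widehat P+C_\epsilon$. By \eqref{T2} at time $n_k$, the right side of \eqref{T1} at that time therefore tends to $0$.
\end{proof}

Lemmas \ref{shadow} and \ref{tame}(1) give, for every current $\mu$,
\begin{equation}\label{convex}
|\varphi^j\mu|\lesssim|\mu|+|\varphi^n\mu|\qquad(0\le j\le n).
\end{equation}

\begin{lem}\label{cone}
\begin{enumerate}
\item $W_-=\Curr(G)\cap B^s$. This cone is spanned by finitely many ergodic currents. A power of $\varphi$ multiplies each of them by a number less than $1$.
\item If $\mu$ is a current, $\rho$ is tame, and $\mu-\rho\in B^s$, then $\mu-\rho\in W_-$.
\item A current with no $B^u$-component lies in $\cT+W_-$.
\end{enumerate}
The same holds with $W_+$ in place of $W_-$, $\varphi^{-1}$ in place of $\varphi$, and $B^s$ and $B^u$ exchanged.
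\end{lem}

\begin{proof}
Suppose that $\mu$ has no $B^u$-component, so that $\theta^n|\varphi^n\mu|\to0$. Let $n\to\infty$ in Lemma \ref{shadow}. The currents $\rho$ stay bounded, and a limit $\rho\in\cT$ satisfies $\|\varphi^j\mu-\varphi^j\rho\|\lesssim\theta^j$ for all $j\ge0$. Thus $\mu-\rho\in B^s$, and (3) will follow from (2).

(1) If $\mu\in W_-$, then $\mu$ has no $B^u$-component, and the current $\rho$ just found has $\varphi^j\rho\to0$. By Lemma \ref{tame}(2), $\rho=0$, so $\mu\in B^s$. The reverse inclusion is clear. Every current below an element of $W_-$ lies in $W_-$, and mutually singular currents are linearly independent. Since $B^s$ is finite-dimensional, $W_-$ is spanned by finitely many ergodic currents. Their rays are permuted by $\varphi$, so a power of $\varphi$ fixes each ray, necessarily contracting it.

(2) The signed currents in $B^s$ form a finite-dimensional invariant space. On it, the norm of $E^*$ is equivalent to the length of the total variation measure. Taking total variation commutes with $\varphi$. So the positive and negative parts of $\mu-\rho$ lie in $W_-$, and $\mu-\rho$ is a real combination of the ergodic currents $\nu_i$ from (1). No $\nu_i$ is a component of $\rho$, since $\nu_i$ grows exponentially under $\varphi^{-1}$ and $\rho$ does not. Hence the coefficient of $\nu_i$ in $\mu-\rho$ equals its coefficient in $\mu$, which is nonnegative.

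The last statement follows by reversing time.
\end{proof}

Pass to a further power that fixes the extreme rays of $W_\pm$. All the statements above persist. The resulting power of the original automorphism is the $\varphi^p$ of Theorems \ref{A} and \ref{B}, and we continue to write $\varphi$ for it.

\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that $\mu$ has no $B^u$-component. By Lemma \ref{cone}, $\mu=\rho+\nu$ with $\rho\in\cT$ and $\nu\in W_-$. If $\rho\neq0$, Lemma \ref{tame}(2) gives the limit, with $\lambda=1$. If $\rho=0$, the limit exists with $s=0$ and with $\lambda<1$ the largest eigenvalue occurring in $\nu$.

Otherwise, the Jordan form of $\Phi$ on $B^u$ gives
\[
\frac{\varphi^n\mu}{n^s\lambda^n}=\xi_n+o(1),\qquad \xi_n=\sum_i\omega_i^n\zeta_i .
\]
Here $\lambda>1$ and $s<\dim B^u$, the $\omega_i$ are distinct numbers of modulus one, and $\zeta_i\ne0$ is an eigenvector with eigenvalue $\lambda\omega_i$. The sequence $\xi_n$ is recurrent, so each of its terms is an accumulation point of the left side. Thus each $\xi_n$ is a current in $B^u$, that is, an element of $W_+$. It follows that each $\zeta_i$ lies in the complex span of $W_+$, where all eigenvalues are positive. So the sum has a single term, with $\omega=1$, and the limit exists.

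In all cases $(s,\lambda)$ lies in a finite set, and $\varphi\mu_\infty=\lambda\mu_\infty$ follows from the existence of the limit. The last assertion of the theorem follows from Theorem \ref{A}, whose proof below does not use it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By the preceding proof, $\mu$ has bounded forward orbit exactly when it is the sum of a fixed current and an element of $W_-$. This is (2). Both cones are closed and have compact bases, so $H_0(\varphi)$ is compact.

Let $V_+$ be the set of limits $\nu=\lim\varphi^{n_k}\mu_k$ with $\mu_k\to0$ and $n_k\to\infty$. It contains $W_+$, and it is invariant under the original automorphism, which commutes with $\varphi$. Given such a limit, let $\rho_k$ shadow $\mu_k$ up to time $n_k$ as in Lemma \ref{shadow}. Then $\rho_k\to0$, and $\varphi^{n_k}\rho_k$ is bounded. By Lemma \ref{tame}(3), along a subsequence $\varphi^{n_k}\rho_k$ converges to some $\eta\in\cT$ that is a combination of a fixed finite list of $\varphi$-fixed rational currents. Taking $j=n_k-i$ in Lemma \ref{shadow} and letting $k\to\infty$ gives
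\[
\|\varphi^{-i}\nu-\varphi^{-i}\eta\|\lesssim\theta^i\qquad(i\ge0).
\]
So $\nu-\eta\in B^u$, and $\nu-\eta\in W_+$ by Lemma \ref{cone}. If no current has unbounded polynomial growth, then each $\rho_k$ is fixed by Lemma \ref{tame}(2), and $\eta=0$.

Define $\Delta_+$ to be the convex hull of the ergodic components of the elements of $V_+$. We have shown that it is an invariant simplex satisfying (1).

Now let $K\subset\PC(G)\setminus H_0(\varphi)$ be compact, and represent its points by currents of length one. For each $R$, the open sets $\{|\varphi^j\mu|>R\}$, $j\ge0$, cover $K$, so finitely many of them do. By \eqref{convex}, $|\varphi^n\mu|\to\infty$ uniformly on $K$. Suppose that $[\mu_k]\in K$ and $n_k\to\infty$, and that $\varphi^{n_k}[\mu_k]\notin U$ for an open neighborhood $U$ of $\Delta_+$. The currents $\mu_k/|\varphi^{n_k}\mu_k|$ tend to $0$, and their images under $\varphi^{n_k}$ have length one. These images accumulate at a nonzero element of $V_+$, whose class lies in $\Delta_+$. This is a contradiction.

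So the convergence holds for the power we passed to. It holds for the original automorphism too, by applying it to the first $p$ iterates of $K$. The statement for $\varphi^{-1}$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $g$ has infinite order and a periodic conjugacy class, then $[\eta_g]\in H_0(\varphi)\cap H_1(\varphi)$. Conversely, let $\varphi$ be atoroidal. No nonzero rational current $\eta_g$ is periodic, since otherwise a power of $g$ would have a periodic conjugacy class. By Lemma \ref{tame}(2), no nonzero rational current is tame, so $\cT=\{0\}$. Lemma \ref{cone}(3) and Theorem \ref{A}(1) give $H_0(\varphi)=\mathbb PW_-=\Delta_-$ and $H_1(\varphi)=\mathbb PW_+=\Delta_+$. These sets are disjoint because $B^s\cap B^u=\{0\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFH} M.~Bestvina, M.~Feighn and M.~Handel. Laminations, trees, and irreducible automorphisms of free groups. \emph{Geom. Funct. Anal.} 7 (1997), 215--244.

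\bibitem{BH} M.~Bestvina and M.~Handel. Train tracks and automorphisms of free groups. \emph{Ann. of Math.} 135 (1992), 1--51.

\bibitem{Bo} F.~Bonahon. Geodesic currents on negatively curved groups. In \emph{Arboreal group theory}, Springer, 1991, 143--168.

\bibitem{Bow1} B.~H.~Bowditch. Cut points and canonical splittings of hyperbolic groups. \emph{Acta Math.} 180 (1998), 145--186.

\bibitem{Bow2} B.~H.~Bowditch. Relatively hyperbolic groups. \emph{Internat. J. Algebra Comput.} 22 (2012), 1250016.

\bibitem{Br1} P.~Brinkmann. Hyperbolic automorphisms of free groups. \emph{Geom. Funct. Anal.} 10 (2000), 1071--1089.

\bibitem{Br2} P.~Brinkmann. Dynamics of free group automorphisms. arXiv:math/0308199.

\bibitem{CMR} S.~Cantrell, D.~Mart\'inez-Granado and E.~Reyes. A geometric correspondence for reparameterizations of geodesic flows. arXiv:2605.02585.

\bibitem{CU} M.~Clay and C.~Uyanik. Atoroidal dynamics of subgroups of $\Out(F_N)$. arXiv:1901.02071.

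\bibitem{CHHL} R.~Coulon, A.~Hilion, C.~Horbez and G.~Levitt. PolExp growth for automorphisms of toral relatively hyperbolic groups. arXiv:2512.05569.

\bibitem{DK} F.~Dahmani and S.~Krishna M~S. Relative hyperbolicity of hyperbolic-by-cyclic groups. arXiv:2006.07288.

\bibitem{EPS} V.~Erlandsson, H.~Parlier and J.~Souto. Counting curves, and the stable length of currents. arXiv:1612.05980.

\bibitem{EU} V.~Erlandsson and C.~Uyanik. Length functions on currents and applications to dynamics and counting. arXiv:1803.10801.

\bibitem{Gue} Y.~Guerch. North-South type dynamics of relative atoroidal automorphisms of free groups on a relative space of currents. arXiv:2203.04112.

\bibitem{GL1} V.~Guirardel and G.~Levitt. Splittings and automorphisms of relatively hyperbolic groups. \emph{Groups Geom. Dyn.} 9 (2015), 599--663.

\bibitem{GL2} V.~Guirardel and G.~Levitt. JSJ decompositions of groups. \emph{Ast\'erisque} 395 (2017).

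\bibitem{Gup} R.~Gupta. Relative currents. arXiv:1611.01668.

\bibitem{Hen} H.~Hennion. Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. \emph{Proc. Amer. Math. Soc.} 118 (1993), 627--634.

\bibitem{Hr} G.~C.~Hruska. Relative hyperbolicity and relative quasiconvexity for countable groups. \emph{Algebr. Geom. Topol.} 10 (2010), 1807--1856.

\bibitem{Iva} N.~V.~Ivanov. \emph{Subgroups of Teichm\"uller modular groups}. Amer. Math. Soc., 1992.

\bibitem{Kato} T.~Kato. \emph{Perturbation theory for linear operators}. Second edition, Springer, 1976.

\bibitem{Lev} G.~Levitt. Automorphisms of hyperbolic groups and graphs of groups. \emph{Geom. Dedicata} 114 (2005), 49--70.

\bibitem{Lin} P.~A.~Linnell. On accessibility of groups. \emph{J. Pure Appl. Algebra} 30 (1983), 39--46.

\bibitem{LU} M.~Lustig and C.~Uyanik. North-South dynamics of hyperbolic free group automorphisms on the space of currents. arXiv:1509.05443.

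\bibitem{Ly} R.~A.~Lyman. Train track maps on graphs of groups. \emph{Groups Geom. Dyn.} 16 (2022); arXiv:2102.02848.

\bibitem{Martin} R.~Martin. \emph{Non-uniquely ergodic foliations of thin-type, measured currents and automorphisms of free groups}. Ph.D. thesis, UCLA, 1995.

\bibitem{Th} W.~P.~Thurston. On the geometry and dynamics of diffeomorphisms of surfaces. \emph{Bull. Amer. Math. Soc.} 19 (1988), 417--431.

\bibitem{U1} C.~Uyanik. Generalized north-south dynamics on the space of geodesic currents. arXiv:1311.1470.

\bibitem{U2} C.~Uyanik. Hyperbolic extensions of free groups from atoroidal ping-pong. arXiv:1711.07923.

\end{thebibliography}

\end{document}
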